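\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}

\newcommand\eee{\mathbf{e}}
\newcommand\nnn{\mathbf{n}}
\newcommand\RRR{\mathbb{R}}
\newcommand\CCC{\mathbb{C}}
\newcommand\SSS{\mathbb{S}}
\newcommand\ZZZ{\mathbb{Z}}
\newcommand\PPP{\mathbb{P}}
\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\allowdisplaybreaks
\begin{document}
\title[Embedded minimal hypersurfaces]{Embedded minimal hypersurfaces with
zero Gauss--Kronecker curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Minimal hypersurface, ruled hypersurface, Gauss--Kronecker curvature}
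\subjclass[2020]{53C42, 53A10, 53C24}

\begin{abstract}
We prove that cylinders over minimal surfaces are the only complete embedded
minimal hypersurfaces of $\RRR^4$ with zero Gauss--Kronecker curvature.
Neither properness nor a curvature bound is assumed. This answers a question
of Hasanis, Savas-Halilaj and Vlachos for embedded hypersurfaces. We also
prove that the only such hypersurfaces in the four dimensional sphere are the
equator and Cartan's minimal hypersurface.
\end{abstract}

\maketitle

\section{Introduction}

The Gauss--Kronecker curvature of a hypersurface is the determinant of its
shape operator $A$. We study the minimal hypersurfaces of $\RRR^4$ and of the
unit sphere $\SSS^4$ on which it vanishes. Their principal curvatures are
$\lambda,0,-\lambda$, and where $\lambda\ne0$ they are ruled by geodesics of
the ambient space tangent to $\ker A$. Local examples are plentiful; see the
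Gauss parametrization in \cite{DG} and the twisted cones in \cite{B}. Our
hypersurfaces are connected, and \emph{embedded} means injectively immersed,
not necessarily properly.

The first part of the paper concerns $\RRR^4$. Dajczer and Gromoll \cite{DG}
proved that a complete minimal hypersurface of $\RRR^{n+1}$, $n\ge4$, is rigid
unless it splits off a factor $\RRR^{n-3}$, and they left dimension three
open. The missing case is that of zero Gauss--Kronecker curvature. Hasanis,
Savas-Halilaj and Vlachos \cite{HSV1} asked whether a complete minimal
hypersurface of $\RRR^4$ with this property must be a cylinder over a minimal
surface. They proved that it is when $A$ has no zeros and the scalar curvature
is bounded below. The best published result known to us is due to Dajczer,
Kasioumis, Savas-Halilaj and Vlachos \cite{DKSV1}. It assumes the Omori--Yau
maximum principle, which holds if the immersion is proper or if the scalar
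curvature does not decrease too fast. This does not cover embedded
hypersurfaces, since a complete embedded minimal hypersurface of $\RRR^4$ need
not be proper \cite{AM}.

We show in Theorem \ref{thm:euclid} that the answer is yes for every embedded
hypersurface. It is enough that the hypersurface never crosses itself
transversally. In Theorem \ref{thm:higher} we deduce that, in every dimension
$n\ge3$, a complete embedded minimal hypersurface of $\RRR^{n+1}$ is either
isometrically rigid or a cylinder over a surface.

Our first step parallels the method by which Kim, Koh, Lee, Shin and Yang \cite{KKLSY}
classified the ruled minimal surfaces of the Heisenberg group. One solves the
Jacobi equation along a whole ruling, expands the mean curvature in linearly
independent functions of the parameter of the ruling, and sets each
coefficient equal to zero. Here the outcome is that transport along a ruling
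acts on the orthogonal plane as multiplication by a complex number, equal to
$1+tw$ in $\RRR^4$. This fact is known in the language of the splitting tensor
\cite{DG}, \cite{HSV1}, \cite{DKSV1}. Our contribution is to confront it with
embeddedness for all $t$ at once. If the hypersurface is not a cylinder, its
slices by parallel hyperplanes converge, after rescaling, to a pencil of
minimal surfaces in $\RRR^3$ joining an immersion $Y$ to $-Y$. We prove that
all members of the pencil are embeddings of one surface. Linking numbers then
force this surface to have genus zero, and the classification of Meeks,
P\'erez and Ros \cite{MPR2} gives a contradiction. The pencil generalizes the
associate family, whose conflict with embeddedness was exploited earlier in
\cite{CMW}.

The second part concerns $\SSS^4$. There the compact immersed examples are
numerous. De Almeida and Brito \cite{AB} and Ramanathan \cite{Ra} described
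them by means of tubes around superminimal surfaces, and complete examples
were treated in \cite{HSV2}, \cite{DKSV2} under curvature hypotheses or the
Omori--Yau principle. We show in Theorem \ref{thm:sphere} that a complete
embedded example is an equator or Cartan's minimal isoparametric hypersurface.

\section{Embedded hypersurfaces in $\RRR^4$}

The results of \S2.1--\S2.6 are also needed for the sphere, so we treat the
two ambient spaces together.

\subsection{Notation}
Let $Q$ be $\RRR^4$ or $\SSS^4\subset\RRR^5$, with curvature $c=0$ or $c=1$.
Put $(\cs t,\sn t)=(1,t)$ or $(\cos t,\sin t)$ accordingly. Except in \S2.5,
and until the end of \S2.6, $M$ is a complete simply connected three-manifold
and $f:M\to Q$ is a minimal isometric immersion with $\det A=0$ which is not
totally geodesic. Let $\nu$ be the unit normal and $\nabla$ the Levi-Civita
connection of $M$. We regard tangent vectors as vectors of $\RRR^{4+c}$.

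Since $f$ is real analytic, the open set $M^*=\{A\ne0\}$ is dense. On $M^*$
let $\eee$ be a local unit vector field spanning $\ker A$. Its integral curves
are the \emph{rulings}. By the theory of relative nullity \cite{DT}, they are
complete geodesics of $M$ which stay in $M^*$, they are mapped to geodesics of
$Q$, and $\nu$ is constant along them.

An \emph{affine chart} at $p\in Q$ is a Cartesian coordinate system centered
at $p$ if $c=0$, and the central projection of the open hemisphere centered at
$p$ onto $T_p\SSS^4$ if $c=1$. The flat connection $D$ of the chart and the
connection $\overline\nabla$ of $Q$ are related by
\begin{equation}\label{eq:proj}
D_\xi\eta=\overline\nabla_\xi\eta+\phi(\xi)\eta+\phi(\eta)\xi
\end{equation}
for a one-form $\phi$. So geodesics are lines in the chart, and the second
fundamental forms of a hypersurface for the two connections are proportional.

A \emph{transverse double point} of a hypersurface immersion is a pair of
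points with the same image and different tangent hyperplanes. Such a pair
persists under $C^1$ small perturbations. The universal covering of an
embedded hypersurface has none.

\subsection{Mean curvature along a ruling}
Let $J$ be a rotation by a right angle in the plane $\eee^\perp\subset TM$, and
let $C\xi=\nabla_\xi\eee$ for $\xi\in\eee^\perp$.

\begin{lemma}\label{lem:conformal}
On $M^*$ we have $C=u+vJ$ for real functions $u$ and $v$.
\end{lemma}

\noindent[Proof] Let $\Phi_t(x)=\exp_x(t\eee)$. Then
$f\circ\Phi_t=(\cs t)f+(\sn t)\eee$ and $\nu\circ\Phi_t=\nu$. The plane
$\eee^\perp$ is constant along a ruling as a subspace of $\RRR^{4+c}$, and the
Jacobi field starting at $\xi\in\eee^\perp$ is $(\cs t+\sn t\,C)\xi$. Let $A_t$
be the shape operator at $\Phi_t(x)$ restricted to this plane.
Differentiating $\nu\circ\Phi_t=\nu$ gives
\begin{equation}\label{eq:At}
A_t\,(\cs t+\sn t\,C)=A_0 .
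\end{equation}
Since $A_0$ is invertible, so is $\cs t+\sn t\,C$, and
\[
\det(\cs t+\sn t\,C)\,A_t=\cs t\,A_0+\sn t\,A_0\adj C,
\qquad \adj C=\tr C-C .
\]
The left side is symmetric, and it is trace free by minimality. As $\cs$ and
$\sn$ are linearly independent, both $A_0$ and $A_0\adj C$ are symmetric and
trace free. Equivalently, both anticommute with $J$. Hence $\adj C$ commutes
with $J$, and so does $C$. \qed

\subsection{The derivatives of $w$}
Put $w=u+iv$. For a local unit field $\xi\perp\eee$ put $m=\xi-iJ\xi$, and
extend the inner product complex bilinearly. Then $Cm=wm$,
$\langle m,m\rangle=0$ and $\langle m,\bar m\rangle=2$. If
$\mu,\bar\mu,\epsilon$ is the coframe dual to $m,\bar m,\eee$, then
\begin{equation}\label{eq:frame}
df=m\mu+\bar m\bar\mu+\eee\,\epsilon,\qquad
d\eee=wm\mu+\bar w\bar m\bar\mu-cf\epsilon .
\end{equation}
The following identities are essentially those of \cite{HSV1}, \cite{DKSV1}
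and \cite{DKSV2}.

\begin{lemma}\label{lem:equations}
On $M^*$ we have
\begin{gather}
\bar m(w)=0,\qquad \eee(w)=-(w^2+c),\qquad \Delta w=0,\label{eq:w}\\
\Delta\eee=-|d\eee|^2\eee-2c(\dv\eee)f,\qquad |d\eee|^2=2|w|^2+c.\label{eq:e}
\end{gather}
\end{lemma}

\noindent[Proof] By \eqref{eq:frame},
$d\eee-w\,df=(\bar w-w)\bar m\bar\mu-(w\eee+cf)\epsilon$. Take the exterior
derivative and pair it with $\bar m$. Since
$\langle\bar m,\bar m\rangle=\langle d\bar m,\bar m\rangle=0$, we get
$dw\wedge\mu=(w^2+c)\mu\wedge\epsilon$. This gives the first two equations.

Next, $\nabla_\eee\eee=0$ and $\nabla_m\bar m=\alpha\bar m-2w\eee$ for some
function $\alpha$. Also $\Delta=\nabla^2(m,\bar m)+\nabla^2(\eee,\eee)$.
Therefore $\Delta w=2w\,\eee(w)+\eee(\eee(w))=0$. By minimality the derivative
of $\bar m$ along $m$ in $\RRR^{4+c}$ is $\alpha\bar m-2w\eee-2cf$. Using
$m(\bar w)=0$, we find
\[
\Delta\eee=\bar w(\alpha\bar m-2w\eee-2cf)-(\alpha\bar w\bar m+2cwf)-c\,\eee .
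\]
This is \eqref{eq:e}, because $\dv\eee=w+\bar w$. \qed

\subsection{Totally geodesic points}
We now extend the rulings over the zeros of $A$. An extension of this kind
also appears in \cite{DKSV1}; we give a direct proof.

\begin{lemma}\label{lem:extension}
The line field $\ker A$ on $M^*$ extends smoothly to $M$.
\end{lemma}

\noindent[Proof] Let $A(x_0)=0$. In an affine chart at $f(x_0)$, write a
neighborhood of $x_0$ as a graph $x_4=h(x_1,x_2,x_3)$ with $h(0)=0$ and
$dh(0)=0$. Let $h_d$ be the first nonzero homogeneous term of $h$, so that
$d\ge3$. The lowest order terms of $\tr A=0$ and $\det A=0$ say that $h_d$ is
harmonic and $\det\Hess h_d=0$. A form in three variables with vanishing
Hessian determinant has linearly dependent partial derivatives \cite{GN}.
After a rotation we therefore have $h_d=\re\big(\gamma(x_1+ix_2)^d\big)$ with
$\gamma\ne0$.

On the plane $x_3=0$ put $y=(x_1,x_2)$ and $r=|y|$. Let
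$H=(\partial_i\partial_jh)_{i,j\le2}$ and
$b=(\partial_1\partial_3h,\partial_2\partial_3h)$. For small $r>0$ the matrix
$H$ is invertible, and
\[
H^{-1}=O(r^{2-d}),\quad dH=O(r^{d-3}),\quad b=O(r^{d-1}),\quad db=O(r^{d-2}).
\]
The kernel of $\Hess h$ is spanned by $(\zeta,1)$, where $\zeta=-H^{-1}b$. The
estimates give $\zeta=O(r)$ and $d\zeta=O(1)$. So $\zeta$ is Lipschitz near
$y=0$, with $\zeta(0)=0$.

It follows that $(y,t)\mapsto(y+t\zeta(y),t)$ is a bi-Lipschitz homeomorphism
between neighborhoods of the origin of $\RRR^3$. For $y\ne0$ the segment
$t\mapsto(y+t\zeta(y),t)$ is the projection of a piece of a ruling. Hence,
near $x_0$, the set $M\setminus M^*$ lies over the $x_3$-axis, and $\eee$
extends to a Lipschitz field. Equation \eqref{eq:e} holds off a smooth curve,
and $d\eee$ is bounded. A curve has codimension two, so a cutoff argument
shows that \eqref{eq:e} holds weakly across it. The right side is bounded, so
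$\eee$ is of class $C^{1,\alpha}$, and then it is smooth by Schauder theory.
\qed

\medskip

Since $M$ is simply connected, $\eee$, $J$ and $w$ can now be chosen globally.
The identities \eqref{eq:frame}--\eqref{eq:e} hold on $M$ by continuity. All
integral curves of $\eee$ are complete and are mapped to geodesics of $Q$,
with $\nu$ constant along them. We call all of them rulings.

\begin{lemma}\label{lem:sign}
Either $c=0$ and $\eee$ is a constant vector, or $v$ has no zeros.
\end{lemma}

\noindent[Proof] Along a ruling, $w$ solves $w'=-(w^2+c)$ on the whole real
line. A real solution blows up in finite time unless $c=0$ and the solution is
zero. This settles the case $c=1$. For $c=0$ it shows that $w$ takes no
nonzero real value.

Let $c=0$. If $w\equiv0$, then $d\eee=0$. Otherwise suppose that $w(x)=0$. The
harmonic function $w$ is analytic, so it has a first nonzero homogeneous term
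$W$ at $x$, of degree $d\ge1$. Use coordinates whose coordinate vectors at $x$
are $\xi,J\xi,\eee$. By \eqref{eq:w}, $(\partial_1+i\partial_2)W=0$ and
$\partial_3W=0$, so $W=\gamma(x_1+ix_2)^d$. On a small circle in the plane
$x_3=0$, the function $w$ then has no zeros and winds $d$ times around $0$. So
it takes a nonzero real value, which is impossible. \qed

\medskip

In the second case we replace $J$ by $-J$ if necessary and assume $v>0$.

\subsection{Pencils of minimal surfaces}
Let $\Sigma$ be a simply connected Riemann surface, and let
$Y:\Sigma\to\RRR^3$ be a conformal minimal immersion with Gauss map $\nnn$.
Let $G$ be a holomorphic function with $\im G>0$, and let $Z:\Sigma\to\RRR^3$
satisfy $\partial Z=G\,\partial Y$. We call
\[
Y^\theta=\cos\theta\,Y+\sin\theta\,Z,\qquad\theta\in\RRR,
\]
a \emph{pencil} through $Y$. The function $\cos\theta+G\sin\theta$ has no
zeros, so every $Y^\theta$ is a conformal minimal immersion with Gauss map
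$\nnn$. For $G=i$ this is the associate family. In general $Y^\theta$ need not
be complete when $Y$ is.

We use three theorems on connected minimal surfaces in $\RRR^3$.
\begin{itemize}
\item[(a)] A complete oriented immersed minimal surface with a positive Jacobi
function is flat \cite{FS}.
\item[(b)] A complete embedded minimal surface with bounded curvature is
properly embedded \cite{Ro}, \cite{MR}.
\item[(c)] A properly embedded minimal surface of genus zero is a plane, a
helicoid, a catenoid or a Riemann minimal example \cite{MPR2}.
\end{itemize}
We also use an elementary fact. Suppose that a solution of a homogeneous
linear second order elliptic equation with analytic coefficients on a
connected surface vanishes somewhere, but not identically. Then it has a zero
at which its differential is nonzero. Indeed, in suitable coordinates its
first Taylor term at a zero is $\re(\gamma z^d)$.

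\begin{lemma}\label{lem:same}
Suppose that $Y$ is complete and not flat, and that no $Y^\theta$ has a
transverse double point. If $Y^\theta(a)=Y^\theta(b)$ for one $\theta$, then
the same is true for all $\theta$.
\end{lemma}

\noindent[Proof] Fix $\theta$, and consider the set of pairs
$(a,b)\in\Sigma\times\Sigma$ with $Y^\theta(a)=Y^\theta(b)$. At such a pair the
two sheets are tangent. Applying the fact above to the difference of their
graph functions, we see that the sheets coincide. So this set is a closed two
dimensional submanifold of $\Sigma\times\Sigma$, and its projections $p_1,p_2$
to $\Sigma$ are local diffeomorphisms.

Let $\mathcal D$ be a component, with the complex structure induced by $p_1$.
Since $Y^\theta\circ p_1=Y^\theta\circ p_2$, the map $p_2$ is holomorphic or
antiholomorphic, and $\nnn\circ p_2=\pm\nnn\circ p_1$. Write $\nnn$ for
$\nnn\circ p_1$ and put
\[
V=Y^{\theta+\pi/2}\circ p_2-Y^{\theta+\pi/2}\circ p_1,\qquad
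\psi=\langle V,\nnn\rangle .
\]
The map $V$ is harmonic and $\langle dV,\nnn\rangle=0$. Together with
$\Delta\nnn=-|d\nnn|^2\nnn$, this gives the conformally invariant Jacobi
equation
\begin{equation}\label{eq:jacobi}
\Delta\psi+|d\nnn|^2\psi=0 .
\end{equation}
We claim that $\psi\equiv0$.

Suppose first that $\psi$ vanishes somewhere but not identically. Choose a
point where $\psi=0$ and $d\psi\ne0$. For small $s$, write the two
corresponding sheets of $Y^{\theta+s}$ as graphs over one fixed plane. The
difference of the graph functions vanishes for $s=0$, so it equals
$s\,\delta(\cdot,s)$ with $\delta$ smooth. The function $\delta(\cdot,0)$ is
the difference $\psi$ of the normal velocities, multiplied by a function
without zeros. Hence, for small $s\ne0$, $\delta(\cdot,s)$ has a zero with
nonzero differential. This is a transverse double point of $Y^{\theta+s}$,
contrary to the hypothesis.

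Suppose next that $\psi$ has no zeros. Let $g$ be the complete metric induced
by $Y$, and let $k_i=(\cos\theta+G\sin\theta)\circ p_i$. Then
$|k_1|^2p_1^*g=|k_2|^2p_2^*g$. If $\sin\theta=0$, put $q=1$. Otherwise put
$q=k_1/k_2$ or $q=-k_1/\bar k_2$, according as $p_2$ is holomorphic or
antiholomorphic. In the last two cases $q$ is a quotient of two holomorphic
functions with values in the same open half-plane bounded by $\RRR$. So in all
cases $q$ is holomorphic, it omits $(-\infty,0]$, and $p_2^*g=|q|^2p_1^*g$.
Take the square root with $\re\sqrt q>0$. Then
\[
|1+\sqrt q|^4\ge(1+|q|)^2\ge1+|q|^2 .
\]
The holomorphic form $(1+\sqrt q)^2p_1^*\partial Y$ defines a minimal immersion
of the universal covering of $\mathcal D$, with Gauss map $\nnn$. Its metric
is at least $p_1^*g+p_2^*g$, which is complete because $\mathcal D$ is closed
in $\Sigma\times\Sigma$. By \eqref{eq:jacobi}, $|\psi|$ is a positive Jacobi
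function on it. So $\nnn$ is constant by (a), and $Y$ is flat. This
contradiction proves the claim.

Differentiating $\langle V,\nnn\rangle=0$ gives $\langle V,d\nnn\rangle=0$.
Since $d\nnn$ has rank two off a discrete set, $V=0$. Thus $Y^\theta$ and
$Y^{\theta+\pi/2}$ both take equal values at $a$ and $b$, and they span the
pencil. \qed

\begin{lemma}\label{lem:link}
Let $S$ be an oriented surface and let $Y^\theta:S\to\RRR^3$,
$0\le\theta\le\pi$, be a smooth family of injective immersions with a common
unit normal $\nnn$. If $Y^\pi=-Y^0$, then $S$ has genus zero.
\end{lemma}

\noindent[Proof] Otherwise $S$ contains simple closed curves $\alpha$ and
$\beta$ which meet transversally in exactly one point. Let $K$ be a compact
neighborhood of their union. There is an $\varepsilon>0$ such that
$(a,s)\mapsto Y^\theta(a)+s\nnn(a)$ embeds $K\times[-\varepsilon,\varepsilon]$
for every $\theta\in[0,\pi]$. The linking numbers
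\[
\ell_\pm=\lk\big(Y^\theta\circ\alpha,\
(Y^\theta\pm\varepsilon\nnn)\circ\beta\big)
\]
are therefore independent of $\theta$. The band between the two displaced
copies of $\beta$ meets $Y^\theta\circ\alpha$ once, transversally, so
$\ell_+-\ell_-=\pm1$. On the other hand
$Y^\pi+\varepsilon\nnn=-(Y^0-\varepsilon\nnn)$, and the map $x\mapsto-x$
reverses the orientation of $\RRR^3$. Hence $\ell_+=-\ell_-$. This gives
$2\ell_+=\pm1$, which is absurd. \qed

\begin{prop}\label{prop:pencil}
If $Y$ is complete and not flat and has bounded curvature, then every pencil
through $Y$ has a member with a transverse double point.
\end{prop}

\noindent[Proof] Suppose not. Sheets of $Y$ that meet coincide, so identifying
the points with the same image gives a surface $S$, covered by $\Sigma$, on
which $Y$ is a complete embedding. By (b) it is proper, and so $S$ is
orientable. Hence $\nnn$ and the complex structure descend to $S$. By Lemma
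\ref{lem:same}, every $Y^\theta$ descends to an injective immersion of $S$. In
particular $Z$ and $G$ descend.

By Lemma \ref{lem:link}, $S$ has genus zero. By (c), $Y(S)$ is a helicoid, a
catenoid or a Riemann example. Each of these is conformally a sphere with a
countable compact set removed, and so carries no nonconstant bounded
holomorphic function. Thus $G$ is constant. Then $(Z-\re G\,Y)/\im G$ is a
conjugate surface of $Y$. It is a multiple of a member of the pencil, so it is
single valued and injective on $S$. But the catenoid and the Riemann examples
have nonzero flux along their horizontal circles, so their conjugates are not
single valued. The conjugate of the helicoid covers a catenoid infinitely many
times, so it is not injective. \qed

\subsection{A pencil as a limit of slices}
We return to $f:M\to Q$. Recall the Omori--Yau principle \cite{Y}: on a
complete manifold with Ricci curvature bounded below, a smooth function $h$
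which is bounded above admits a sequence of points along which $h\to\sup h$
and $\limsup\Delta h\le0$.

\begin{prop}\label{prop:blowup}
Suppose that $f$ has no transverse double point and that $v>0$. Then $c=1$ and
$|A|+|w|$ is bounded.
\end{prop}

\noindent[Proof] Put $\Lambda=|A|+|w|>0$, and suppose that $c=0$ or that
$\Lambda$ is unbounded. We construct a pencil which contradicts Proposition
\ref{prop:pencil}. We pass to subsequences without comment, and convergence
means smooth convergence on compact sets.

\smallskip
\emph{Step 1. Rescaling.} Choose points $y_j\in M$, with
$\Lambda(y_j)\to\infty$ if $c=1$. There are points $x_j$ such that
$\Lambda_j=\Lambda(x_j)\ge\Lambda(y_j)$ and $\Lambda\le2\Lambda_j$ on the
intrinsic ball of radius $j/\Lambda_j$ about $x_j$. To find $x_j$, start at
$y_j$, and whenever the condition fails move to a point of the ball where
$\Lambda$ has more than doubled. The process stops, for otherwise $\Lambda$
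would be unbounded on a Cauchy sequence.

Multiply lengths in $Q$ by $\Lambda_j$. This divides $A$ and $w$ by
$\Lambda_j$, and $c$ by $\Lambda_j^2$. From now on we use the rescaled
quantities. Take the affine chart at $f(x_j)$, dilated by $\Lambda_j$ and
rotated so that $\eee(x_j)=\partial_4$. In these charts the ambient metrics
converge to the Euclidean metric. The second fundamental forms are uniformly
bounded on intrinsic balls whose radii tend to infinity. So the immersions,
based at $x_j$, converge to a complete minimal immersion
$f_\infty:M_\infty\to\RRR^4$. We replace $M_\infty$ by its universal covering.
Thus each compact part of $M_\infty$ is mapped to $M$ by local diffeomorphisms
whose compositions with the rescaled immersions converge to $f_\infty$.

The fields $\eee$ have uniformly bounded derivatives and satisfy \eqref{eq:e},
so they converge too, and so do the functions $w$. On $M_\infty$ the equations
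\eqref{eq:frame} and \eqref{eq:w} hold with $c=0$. Moreover $|A|+|w|\le2$, and
$|A|+|w|=1$ at the base point. By \eqref{eq:w},
\[
\Delta|w|^2=2|\nabla w|^2\ge2|\eee(w)|^2=2|w|^4\qquad\text{on }M_\infty .
\]
As in \cite{HSV1}, the Omori--Yau principle gives $w=0$ on $M_\infty$. Hence
$\eee=\partial_4$ there, $M_\infty=\Sigma\times\RRR$, and
$f_\infty(a,\tau)=(Y(a),\tau)$. Here $\Sigma$ is simply connected and $Y$ is a
complete minimal immersion with bounded curvature. It is not flat, since
$|A|=1$ at the base point $(a_0,0)$.

\smallskip
\emph{Step 2. The slices.} Map $\Sigma\times\{0\}$ to $M$ by the approximating
maps, and slide each point along its ruling until $x_4=0$. On an exhaustion of
$\Sigma$ we obtain $\RRR^3$ valued maps $Y_j\to Y$ and $P_j\to0$ such that the
lines
\[
\tau\longmapsto\big(Y_j(a)+\tau P_j(a),\ \tau\big),\qquad\tau\in\RRR,
\]
are the images of rulings in the $j$-th chart. We may assume that $a_0$
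corresponds to $x_j$, so that $Y_j(a_0)=P_j(a_0)=0$.

Write $E=(P_j,1)=\rho_j\eee$, so that $\rho_j\to1$. Identify the tangent plane
of the slice $x_4=0$ with $TM/\RRR\eee\cong\eee^\perp$. This gives complex
structures $J_j$ on the exhausting domains, which converge to a complex
structure on $\Sigma$ for which $Y$ is conformal. Let $\xi$ be tangent to the
slice. By \eqref{eq:proj}, $D_\xi E$ is tangent to $M$ and equals
$(\rho_jC+\phi(E))\xi$ modulo $\eee$. Its last coordinate is zero, so it is
tangent to the slice. Lemma \ref{lem:conformal} therefore gives
\begin{equation}\label{eq:slice}
dP_j=dY_j\circ(u_j+v_jJ_j),\qquad v_j=\rho_jv>0,
\end{equation}
for some real functions $u_j$.

By \eqref{eq:slice}, $Y_j+\tau P_j$ is an immersion for every $\tau\in\RRR$.
Its tangent planes are the intersections of the tangent hyperplanes of $f$
with the hyperplane $x_4=\tau$. So a transverse double point of
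$Y_j+\tau P_j$ would give one of $f$, and there is none.

\smallskip
\emph{Step 3. The pencil.} Put
\[
Z_j=\frac{P_j-u_j(a_0)Y_j}{v_j(a_0)},\qquad
\tilde u_j=\frac{u_j-u_j(a_0)}{v_j(a_0)},\qquad
\tilde v_j=\frac{v_j}{v_j(a_0)} .
\]
Then $dZ_j=dY_j\circ(\tilde u_j+\tilde v_jJ_j)$. The function $v$ is positive
and harmonic on $M$. By the Harnack inequality and interior estimates,
$v/v(x_j)$ converges to a positive function on $M_\infty$. Hence
$\tilde v_j\to\tilde v>0$ on $\Sigma$. From $d(dZ_j)=0$ we get
\[
d\tilde u_j\wedge dY_j=-d\big(\tilde v_j\,dY_j\circ J_j\big).
\]
The right side converges. The linear map $\omega\mapsto\omega\wedge dY$ is
injective on covectors, because $Y$ is an immersion. So $d\tilde u_j$
converges. As $\tilde u_j(a_0)=0$ and $Z_j(a_0)=0$, we obtain limits
$\tilde u_j\to\tilde u$ and $Z_j\to Z$.

With $G=\tilde u+i\tilde v$ we have $Z_z=GY_z$ in a local holomorphic
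coordinate. Then $Z_{z\bar z}=G_{\bar z}Y_z$ is both real and isotropic, so it
vanishes. Thus $G$ is holomorphic with $\im G>0$, and $Y$ and $Z$ span a
pencil.

For each $j$, and for all $\theta$ outside one class modulo $\pi$, the map
$\cos\theta\,Y_j+\sin\theta\,Z_j$ is a nonzero multiple of some
$Y_j+\tau P_j$. Given $\theta$, choose $\theta_j\to\theta$ outside these
classes. By Step 2, $Y^\theta$ is then a limit of immersions without
transverse double points, so it has none. This contradicts Proposition
\ref{prop:pencil}. \qed

\subsection{The classification in $\RRR^4$}

\begin{thm}\label{thm:euclid}
Let $f:M\to\RRR^4$ be a complete minimal hypersurface with zero
Gauss--Kronecker curvature. Suppose that $f$ is embedded or, more generally,
has no transverse double point. Then $M=\Sigma\times\RRR$ and, up to a rigid
motion, $f$ is the cylinder over a complete minimal surface
$\Sigma\to\RRR^3$.
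\end{thm}

\noindent[Proof] We may assume that $f$ is not totally geodesic. Its lift to
the universal covering has no transverse double point. By Proposition
\ref{prop:blowup} the second alternative of Lemma \ref{lem:sign} does not
occur. So a constant unit vector $\eee$ is tangent to $f$ everywhere. Its flow
on $M$ is complete and identifies $M$ with $\Sigma\times\RRR$, where
$\Sigma=f^{-1}(\eee^\perp)$. \qed

\medskip

A complete minimal hypersurface of $\RRR^4$ with constant Gauss--Kronecker
curvature has that constant equal to zero \cite[Theorem 2]{HSV1}. So ``zero''
may be replaced by ``constant'' in the theorem.

\subsection{Higher dimensions}

\begin{thm}\label{thm:higher}
Let $M\subset\RRR^{n+1}$, $n\ge3$, be a complete embedded minimal
hypersurface. If $A$ has rank at most two everywhere, then $M$ is congruent to
$\Sigma\times\RRR^{n-2}$ for a minimal surface $\Sigma\subset\RRR^3$.
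Otherwise every smooth isometric immersion of $M$ into $\RRR^{n+1}$ is
congruent to the inclusion.
\end{thm}

\noindent[Proof] Suppose that the rank is at most two and that $M$ is not a
hyperplane. The reduction to $n=3$ is due to Dajczer and Gromoll \cite{DG},
and we recall it. Where $A\ne0$, the leaves of $\mathcal N=\ker A$ are
complete affine subspaces along which the normal is constant. For
$T\in\mathcal N$ and $\xi\in\mathcal N^\perp\subset TM$, let $C_T\xi$ be the
$\mathcal N^\perp$ component of $\nabla_\xi T$. The proof of Lemma
\ref{lem:conformal} shows that $C_T=u+vJ$ and that $1+tC_T$ is invertible for
all $t$. So $v=0$ implies $C_T=0$, and the linear map $T\mapsto C_T$ has rank
at most one.

Work on a connected open set where this rank is constant, and let
$\mathcal N_0$ be the kernel. For a section $T$ of $\mathcal N_0$, the form
$dT$ has values in $\mathcal N$. If $\mathcal N_0\ne\mathcal N$, let $\eee$ be
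a unit section of $\mathcal N$ orthogonal to $\mathcal N_0$. The
$\mathcal N^\perp$ component of $d(dT)=0$ reads
$\langle dT,\eee\rangle\wedge(d\eee)^{\mathcal N^\perp}=0$. The second factor
has rank two, so $\langle dT,\eee\rangle=0$. In either case $dT$ has values in
$\mathcal N_0$. Hence $\mathcal N_0$ is a constant subspace of dimension at
least $n-3$. By analyticity it is tangent to $M$ everywhere. Therefore
$M=M^3\times\RRR^{n-3}$, and Theorem \ref{thm:euclid} applies to $M^3$.

If the rank is at least three somewhere, then by analyticity it is so on a
dense open set. By the Beez--Killing theorem \cite{DT}, another isometric
immersion is locally congruent to the inclusion on that set. It is then
minimal by continuity, hence analytic, and so the congruence is global. \qed

\section{Embedded hypersurfaces in $\SSS^4$}

Identify $\RRR^5$ with the space of trace free symmetric $3\times3$ matrices,
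on which $SO(3)$ acts irreducibly by conjugation. The three dimensional orbits
in $\SSS^4$ are Cartan's isoparametric hypersurfaces. Exactly one of them is
minimal, namely $\{\det=0\}$, and its principal curvatures are
$\sqrt3,0,-\sqrt3$. We call it \emph{Cartan's minimal hypersurface}.

In \S3.1 and \S3.2, $M\subset\SSS^4$ is a complete embedded minimal
hypersurface with zero Gauss--Kronecker curvature which is not an equator.

\subsection{Compactness}

\begin{lemma}\label{lem:compact}
The hypersurface $M$ is compact, and $w\equiv i$ on its universal covering.
\end{lemma}

\noindent[Proof] By Lemma \ref{lem:sign} and Proposition \ref{prop:blowup}, we
have $v>0$, and $A$ and $w$ are bounded. As in \cite{DKSV2}, it follows from
\eqref{eq:w} and $|w+i|\ge1$ that
\[
\Delta|w-i|^2=2|\nabla w|^2\ge2|w^2+1|^2\ge2|w-i|^2 .
\]
The Omori--Yau principle gives $w\equiv i$.

Since $M$ is complete and embedded and $A$ is bounded, its closure is a
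minimal lamination of $\SSS^4$. If $M$ were not compact, the lamination would
have a limit leaf. A two-sided covering of a limit leaf of a codimension one
minimal lamination is stable \cite{MPR1}. But $\SSS^4$ contains no complete
two-sided stable immersed minimal hypersurface \cite{CLS}, \cite{CMR}. \qed

\subsection{The curve of rulings}
Let $\widehat M$ be the double covering of $M$, possibly disconnected, formed
by the pairs $(x,\eee)$ with $\eee$ a unit tangent to the ruling through $x$.
The map $z=x-i\eee$ embeds $\widehat M$ in $\CCC^5$. Motion along the rulings
multiplies $z$ by complex numbers of modulus one, and the covering involution
is complex conjugation. With $w=i$, the equations \eqref{eq:frame} give
\[
dz=2m\mu+iz\,\epsilon,\qquad
\langle z,z\rangle=\langle z,m\rangle=\langle m,m\rangle=0 .
\]
So the image $\Gamma$ of $\widehat M$ in $\CCC\PPP^4$ is a smooth compact
complex curve, and its tangent lines lie in the quadric
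$\langle z,z\rangle=0$. Moreover $\widehat M\to\Gamma$ is the circle bundle of
the tautological line bundle. Conjugation acts on $\Gamma$ without fixed
points, and $M$ is a circle bundle over the quotient surface $B$.

The next proof is a global form of the argument of Lemma \ref{lem:link}. It
uses the theorem of Crisp and Hillman \cite{CH} that a circle bundle over a
closed nonorientable surface $F$ embeds in $\SSS^4$ only if it is the boundary
of a regular neighborhood of an embedding of $F$. A projective plane in
$\SSS^4$ has normal Euler number $\pm2$ \cite{Ma}. So a circle bundle over
$\RRR\PPP^2$ which embeds in $\SSS^4$ has the quaternion group of order eight
as its fundamental group.

\begin{lemma}\label{lem:quartic}
The curve $\Gamma$ is a rational normal quartic.
\end{lemma}

\noindent[Proof] The hypersurface $M$ divides $\SSS^4$ into two domains
$\Omega_\pm$. The antipodal map $\sigma$ preserves every ruling. Since $\nu$
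is constant along the rulings, $d\sigma(\nu(x))=-\nu(\sigma x)$. Thus $\sigma$
interchanges $\Omega_+$ and $\Omega_-$. With any coefficients, the
Mayer--Vietoris sequence gives
\[
H^1(M)=H^1(\overline\Omega_+)\oplus H^1(\overline\Omega_-),
\]
and $\sigma^*$ interchanges the summands. So $H^1(M)=0$ whenever $\sigma^*$ is
the identity on it. Note that $\sigma$ lifts to the map $z\mapsto-z$ of
$\widehat M$, which is homotopic to the identity.

Suppose that $\widehat M$ is disconnected. Then $\sigma$ is homotopic to the
identity on $M$, so $H^1(M;\ZZZ/p)=0$ for every prime $p$, and
$H_1(M;\ZZZ)=0$. Now $M$ is a circle bundle over a component $\Gamma_0$ of
$\Gamma$, with Euler number $\pm\deg\Gamma_0$. Hence $\deg\Gamma_0=1$ and
$\Gamma_0$ is a line. The real parts of the vectors in a complex plane span at
most four real dimensions, so $M$ lies in an equator. This was excluded.

Thus $\widehat M$ and $\Gamma$ are connected, and $B$ is nonorientable. The
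group $H^1(M;\RRR)$ injects into $H^1(\widehat M;\RRR)$, so $\sigma^*$ is the
identity on it, and it vanishes. Then $H^1(B;\RRR)=0$. Hence $B=\RRR\PPP^2$
and $\Gamma$ is rational. The group $\pi_1(\widehat M)$ has order
$\deg\Gamma$, and by the result quoted above $\pi_1(M)$ has order eight. So
$\deg\Gamma=4$. Finally, the linear span of $\Gamma$ is invariant under
conjugation. Since $M$ lies in no equator, this span is all of $\CCC\PPP^4$.
\qed

\subsection{The classification in $\SSS^4$}

\begin{thm}\label{thm:sphere}
A complete embedded minimal hypersurface of $\SSS^4$ with zero
Gauss--Kronecker curvature is an equator or is congruent to Cartan's minimal
hypersurface.
\end{thm}

\noindent[Proof] Suppose that it is not an equator. By Lemma
\ref{lem:quartic}, in suitable linear coordinates $\Gamma$ is parametrized by
$\gamma(s)=(1,s,s^2,s^3,s^4)$. The symmetric polynomial
$\langle\gamma(s),\gamma(t)\rangle$ has degree at most four in each variable.
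Since $\langle\gamma,\gamma\rangle=0$, it is divisible by $(s-t)^2$. Since
$\langle\gamma',\gamma'\rangle=0$, the symmetric quotient vanishes on the
diagonal too. So the polynomial is a constant multiple of $(s-t)^4$.
Consequently the irreducible representation of $PSL_2(\CCC)$ on $\CCC^5$ which
induces the automorphisms of $\Gamma$ preserves $\langle\cdot,\cdot\rangle$.

Conjugation is an antiholomorphic involution of $\Gamma$ without fixed points.
Its centralizer in $PSL_2(\CCC)$ is a group $H\cong SO(3)$, which acts
transitively on $\Gamma$. For $g\in H$, the matrix of $g$ on $\CCC^5$ and its
complex conjugate induce the same map of $\Gamma$, so they are proportional.
Both have determinant one and $H$ is connected, so they are equal. Thus $H$
acts on $\RRR^5$ orthogonally and irreducibly.

The stabilizer in $H$ of a point $[z]\in\Gamma$ is a circle, and it acts on
the extreme weight vector $z$ by a nontrivial character. Hence $H$ is
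transitive on $\widehat M$ and on $M$. So $M$ is a minimal three dimensional
orbit of the irreducible action of $SO(3)$ on $\RRR^5$, that is, Cartan's
minimal hypersurface. \qed

\subsection{Remark}
Theorem \ref{thm:euclid} does not decide the question of \cite{HSV1} for
hypersurfaces which cross themselves. It shows that a complete example other
than a cylinder must do so. Nor does the proof extend as it stands to
hyperbolic space. There transport along a ruling is multiplication by
$\cosh t+w\sinh t$, so the slices realize only part of the pencil, whereas
Lemma \ref{lem:link} needs the whole path from $Y$ to $-Y$.

\end{document}
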